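\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,mathtools,dsfont,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation and conventions}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathds 1}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathsf E}
\newcommand{\Sp}{\mathsf S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
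\newcommand{\cY}{\mathcal Y}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[Truncated correlations of planar FK-percolation]{Entropic repulsion and pinning for the truncated correlations of the planar random-cluster model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the truncated spin and energy correlations of the off-critical random-cluster and Potts models on $\Z^2$. These correlations are carried by two interfaces. In the Ising model the two repel each other, which produces the Kadanoff--Wu law $n^{-2}\e^{-2\tau n}$, where $\tau$ is the surface tension. We prove this law, up to constants and along the axes, for every cluster weight $1<q\le2$ and every $p\ne p_c$. We also prove that it fails for every $q>4$: near $p_c$ the interfaces are pinned, and the rate of decay is asymptotic to $\tau$ instead of $2\tau$. For large $q$ they are pinned at every temperature. The first result rests on a representation of covariances as sums of positive terms, the second on reflection positivity and self-duality.
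\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Ornstein and Zernike predicted that off-critical correlations decay like $n^{-(d-1)/2}\e^{-mn}$. The best known exception is the ordered phase of the planar Ising model. Kadanoff \cite{Kad} and Wu \cite{Wu} found from the exact solution that its truncated two-point function is of order $n^{-2}\e^{-2\tau n}$, where $\tau$ is the surface tension. The explanation is geometric. Two distant spins are correlated through a contour surrounding both. The upper and lower arcs of this contour cost $\e^{-\tau n}$ each, and they behave like two random walks that avoid each other. Bricmont and Fr\"ohlich \cite{BF} made this picture rigorous at low temperature.

Non-perturbative Ornstein--Zernike theory \cite{CIV,OV18} made it possible to test the picture without integrability. Campanino, Ioffe and Louidor \cite{CIL} obtained the Kadanoff--Wu law for finite connections in supercritical Bernoulli percolation on $\Z^2$. (In higher dimension, finite connections obey the Ornstein--Zernike law \cite{AK,FH}.) Ott and Velenik \cite{OV19} treated even--even correlations of the high-temperature Ising model, using random currents. D'Alimonte \cite{DA} then considered the random-cluster model with any $q\ge1$. He showed that long clusters conditioned on mutual avoidance never pin to each other, although they interact attractively, and he deduced the Kadanoff--Wu law for finite connections.

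The probability of a finite connection is, however, only one of the two terms in the truncated correlation of the Potts model. The other is the covariance of the events that the two points lie in the infinite cluster. It is a difference of probabilities, and for $q\ne2$ no switching lemma removes the cancellation. To our knowledge, even its exponential rate has not been determined non-perturbatively; for instance, the recent analyticity results of \cite{DG} leave the truncated Potts correlation aside.

In this work we show that the second term decides the answer, and that the answer depends on $q$. For $q\le2$ entropic repulsion wins at all temperatures. For $q>4$ it loses near the transition: the correlation length is then almost twice what the two-interface picture predicts.

\subsection{Definitions of the model and of the truncated correlations}

Let $q>1$ and $p\in(0,1)$. The random-cluster measure $\phi_G$ on a finite graph $G$ gives to $\om\in\{0,1\}^{E(G)}$ a probability proportional to $(p/(1-p))^{o(\om)}q^{k(\om)}$. Here $o(\om)$ counts open edges and $k(\om)$ counts clusters. The cluster of $x$ is denoted by $\cC_x$. The dual parameter $p^*$ solves $pp^*=q(1-p)(1-p^*)$.

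On $\Z^2$ the critical point is the self-dual point $p_c=\sqrt q/(1+\sqrt q)$ \cite{BD}. For $p\ne p_c$ there is a unique infinite-volume measure $\phi$. For $p<p_c$ put
\[
\tau(p)=-\lim_{n\to\infty}\tfrac1n\log\phi[0\lr(n,0)]>0 .
\]
For $p>p_c$ put $\tau(p)=\tau(p^*)$; this is the surface tension.

Let $e$ be the edge $\{(0,0),(0,1)\}$. The \emph{energy correlation} is
\[
\En(n)=\Cov(\om_e,\om_{e+(n,0)}).
\]
For $p>p_c$ and $x=(n,0)$, the \emph{truncated spin correlation} is
\begin{equation}\label{eq:S}
\Sp(n)=\phi[0\lr x]-\phi[0\lr\infty]^2
=\phi[0\lr x\nlr\infty]+\Cov(\1_{0\lr\infty},\1_{x\lr\infty}).
\end{equation}
For integer $q$, the Edwards--Sokal coupling shows that $\En$ is a constant multiple of the energy--energy correlation of the Potts model. It also shows that $\frac{q-1}q\Sp(n)=\sum_{c=1}^q\Cov(\1_{\sigma_0=c},\1_{\sigma_x=c})$ in a pure ordered phase.

\begin{notation}
Throughout, $r=q-1$ and $t=p/(p+q(1-p))$. The constants $c,C,K>0$ depend only on $p$ and $q$ and may change from line to line. We write $a\asymp b$ if $cb\le a\le Cb$. For $u=(u_1,u_2)\in\Z^2$ we call $u_1$ the abscissa, and we set
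\[
u^+=u+(1,0),\qquad s(u)=|u|-u_1,\qquad \br u=(1+|u|)^4 .
\]
We write $P^G_{xy}=\phi_G[x\lr y]$. The graph $G\setminus C$ is obtained from $G$ by removing the vertices of $C$, and $P^{G\setminus C}_{xy}=0$ if $x$ or $y$ is in $C$.
\end{notation}

\subsection{Exposition of the results}

We begin with simple bounds that hold for all cluster weights.

\begin{proposition}\label{prop:general}
Let $q>1$ and $p\ne p_c$. The limit $m(p)=-\lim_n\frac1n\log\En(n)$ exists, $m(p)=m(p^*)$, and
\[
c\,n^{-2}\e^{-2\tau n}\le\En(n)\le C\e^{-\tau n}\qquad(n\ge1).
\]
If $p>p_c$, then $c\,\En(n)\le\Sp(n)\le C\e^{-\tau n}$.
\end{proposition}

In particular $\tau\le m\le2\tau$. We say that the two interfaces are \emph{pinned} if $m<2\tau$. Our first main result is that the lower bound above is sharp for $q\le2$.

\begin{theorem}[Kadanoff--Wu law]\label{thm:KW}
Let $1<q\le2$. For every $p\ne p_c$,
\[
\En(n)\asymp n^{-2}\e^{-2\tau n},
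\]
and for every $p>p_c$,
\[
\Sp(n)\asymp n^{-2}\e^{-2\tau n}.
\]
\end{theorem}

The second is that pinning does occur. Let $\tau_c$ be the rate of decay of $\phi^0_{p_c}[0\lr(n,0)]$, where $\phi^0_{p_c}$ is the free critical measure. It is positive for $q>4$ by \cite{DGHMT}.

\begin{theorem}[Pinning]\label{thm:pin}\leavevmode
\begin{enumerate}
\item[(i)] For every real $q>4$, both $m(p)$ and $\tau(p)$ converge to $\tau_c$ as $p\to p_c$. In particular $m(p)/\tau(p)\to1$.
\item[(ii)] There is $q_0$ such that $m(p)<2\tau(p)$ for all $q\ge q_0$ and all $p\ne p_c$.
\end{enumerate}
\end{theorem}

By \cite{DA}, the first term on the right of \eqref{eq:S} is of order $n^{-2}\e^{-2\tau n}$ for all $q$. Combining this with Proposition~\ref{prop:general} and Theorem~\ref{thm:pin} gives the following.

\begin{corollary}
Consider the planar Potts model with $q\ge5$ colours. As $p\downarrow p_c$, the lower and upper exponential rates of $\Sp$ both tend to $\tau_c$, the inverse correlation length of the disordered phase at the transition. For $p>p_c$ close to $p_c$, and for all $p>p_c$ if $q\ge q_0$, the truncated correlation is exponentially larger than the probability of a finite connection.
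\end{corollary}

\begin{remark}
The equality of the ordered and disordered correlation lengths at the transition was observed numerically by Janke and Kappler \cite{JK}. The mechanism is wetting, which is studied at $p=p_c$ in \cite{DGO}. Our proof does not use the results of \cite{DGO}.
\end{remark}

\begin{remark}
We do not treat the range $2<q\le4$. There, scattering theory predicts a bound state in the scaling limit exactly when $q>3$ \cite{CZ,DC}, so the value $2$ in Theorem~\ref{thm:KW} is presumably not optimal. We also do not obtain the prefactor in the pinned regime, nor directions other than the axes.
\end{remark}

\subsection{Background on the random-cluster model}

We refer to \cite{Gri} for the standard facts below.

\medskip\noindent\textbf{Positive association.}
Conditioning on some edges gives the random-cluster measure of the graph in which the closed ones are deleted and the open ones contracted. This measure satisfies the FKG inequality, and it increases with the conditioning. Moreover $\phi_G$ increases with $G$. For $p<p_c$ this defines $\phi_G\le\phi$ for every subgraph $G$ of $\Z^2$, as a monotone limit.

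Let $F,F'$ be increasing and let $\mathcal F$ be generated by finitely many edges. Then both terms in
\begin{equation}\label{eq:total}
\Cov(F,F')=\phi\big[\Cov(F,F'\mid\mathcal F)\big]+\Cov\big(\phi[F\mid\mathcal F],\phi[F'\mid\mathcal F]\big)
\end{equation}
are non-negative. For a single edge this gives an analogue of Graham's inequality \cite{Gra}:
\begin{equation}\label{eq:super}
\Cov(F,F')\ge\Cov(F,\om_e)\Cov(\om_e,F')/\Var(\om_e).
\end{equation}

\medskip\noindent\textbf{Finite energy.}
Given the other edges, $f=\{x,y\}$ is open with probability $p$ if they connect $x$ to $y$, and with probability $t$ otherwise. It follows that
\begin{equation}\label{eq:ES}
\phi_G[\om_f]=\tfrac pq\,(1+rP^G_{xy}).
\end{equation}

\medskip\noindent\textbf{Ratio weak mixing} \cite{Ale}\textbf{.}
Let $p<p_c$, and let $A,B$ depend on the edge sets $E,E'$. Then
\[
\Big|\frac{\phi[A\cap B]}{\phi[A]\phi[B]}-1\Big|\le C\sum_{e\in E,\,e'\in E'}\e^{-c\,d(e,e')}
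\]
whenever the right-hand side is at most $1$.

\medskip\noindent\textbf{Discontinuity} \cite{DGHMT}\textbf{.}
For $q>4$ and $\cosh\lambda=\sqrt q/2$, the radius of $\cC_0$ under $\phi^0_{p_c}$ has an exponential tail with rate $\lambda+2\sum_{k\ge1}\frac{(-1)^k}k\tanh(k\lambda)>0$. This rate is at least $\lambda-2$. Hence
\begin{equation}\label{eq:tauc}
\e^{-\tau_c}\le2\e^2/\sqrt q .
\end{equation}

\subsection{Outline of the proof}

By duality we may take $p<p_c$. The covariance of two edges measures the effect of wiring together the endpoints $v,z$ of the first. We reveal the cluster of $v$ one edge at a time and keep track of this extra wire. At each step its free end, the \emph{mark}, either stays where it is or jumps to the vertex being probed. All the weights are positive. The covariance thus becomes a sum over histories of two particles, the cluster and the mark, which interact at the jumps.

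For $q\le2$, an inequality of Griffiths--Hurst--Sherman type shows that the two particles are dominated by independent ones. This gives $\En(n)\le Cn^{-1}\e^{-2\tau n}$, much as the Lebowitz inequality excludes even bound states in $\varphi^4$ theory \cite{Spe}. The main work is to gain another factor $n^{-1}$. Between two jumps the particles avoid each other, so histories form a renewal process with heavy tails. Each encounter also causes a definite loss with respect to independent particles, so there are few encounters. A bootstrap then shows that the upper bound is that of a single long excursion.

For $q>4$ and $p=p_c$, consider open vertical crossings near the left and right sides of a square of side $L$. Each costs $\e^{-\tau_cL}$. By self-duality, they are joined with conditional probability bounded below, although horizontal crossings are rare. Reflection positivity forbids an influence of this size unless $m\le\tau_c$.

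\subsection{Organization of the paper}

Section~\ref{sec:OZ} collects what we need from Ornstein--Zernike theory. Section~\ref{sec:rep} constructs the representation and proves Proposition~\ref{prop:general}. Theorem~\ref{thm:KW} is proved in Section~\ref{sec:repulsion}, and Theorem~\ref{thm:pin} in Section~\ref{sec:pin}. A standard random walk estimate is postponed to Section~\ref{sec:wal}.

\section{Ornstein--Zernike theory for subcritical clusters}\label{sec:OZ}

In this section $q\ge1$ and $p<p_c$. The following is the main result of \cite{CIV}, in the form with independent pieces obtained in \cite{OV18}; see also \cite[Section 2]{DA}.

\begin{theorem}\label{thm:OZ}
For all $u\in\Z^2$,
\begin{equation}\label{eq:two}
\widehat P(u):=\e^{\tau u_1}\phi[0\lr u]\le C(1+|u|)^{-1/2}\e^{-cs(u)}.
\end{equation}
Moreover, there are a cone $\cY=\{u:|u_2|\le Ku_1\}$, two non-zero finite measures $\rho_L,\rho_R$ and a probability measure $\mathbf P$ on finite connected graphs (pieces), each piece having a displacement, such that the following hold.
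\begin{enumerate}
\item[(a)] The displacements have exponential tails. Under $\mathbf P$ they are the steps of an aperiodic two-dimensional random walk, with positive abscissa and centred ordinate.
\item[(b)] For $u\in\cY$, restrict $\sum_{k\ge0}\rho_L\otimes\mathbf P^{\otimes k}\otimes\rho_R$ to total displacement $u$ and concatenate the pieces. The resulting measure is within total variation distance $C\e^{-c|u|}$ of $\e^{\tau u_1}\phi[\cC_0\in\cdot\,,\ 0\lr u]$.
\item[(c)] If $w$ is a junction between two pieces, then the pieces before $w$ lie in $w-\cY$ and those after $w$ lie in $w+\cY$.
\end{enumerate}
\end{theorem}

Summing \eqref{eq:two} gives $\sum_{u:\,u_1=\ell}\widehat P(u)\le C$ for $\ell\ge0$. We need three more consequences of the theorem.

\begin{lemma}\label{lem:strip}
For all $\ell\ge0$, $\ \sum_{u:\,u_1=\ell}P^{[0,\ell]\times\Z}_{0u}\ge c\,\e^{-\tau\ell}$.
\end{lemma}

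\begin{proof}
Choose $K_0$ such that $\rho_L$ and $\rho_R$ both charge pieces of diameter at most $K_0$. By the renewal theorem, for large $\ell'$, concatenations with such end pieces and with total abscissa $\ell'$ have mass at least $c$. They stay within distance $K_0$ of the intersection of the forward cone from their starting point and the backward cone from their endpoint.

Take $\ell'=\ell-2K_1$ and start from $(K_1,0)$, where $K_1$ is a large constant. By ratio weak mixing, conditioning all edges outside the strip to be closed changes the probability of a connection in that region by a factor at most $2$. Finally, extend the connection by straight segments at both ends, using FKG. Bounded values of $\ell$ are covered by finite energy.
\end{proof}

For $v'_1>v_1$, let $\cE(v,v',z')$ be the increasing event that $\cC_v$ contains $v'$, contains a neighbour of $z'$, and has at least two vertices of abscissa $k$ for every $k$ with $v_1<k<v'_1-1$.

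\begin{lemma}\label{lem:block}
$\e^{\tau(v'_1-v_1)}\phi[\cE(v,v',z')]\le C\e^{-c|v'-v|-c|z'-v'|}$.
\end{lemma}

\begin{proof}
Put $u=v'-v$. If $|z'-v'|\ge K(1+|u|)$ with $K$ large, the claim follows from the exponential decay of the radius of $\cC_v$. Otherwise it is enough to obtain the bound $C\e^{-c|u|}$. For $u\notin\cY$ this is \eqref{eq:two}. For $u\in\cY$, by Theorem~\ref{thm:OZ}(c), the event excludes junctions with abscissa strictly between $v_1$ and $v'_1-1$. So there are boundedly many pieces, and one of them has displacement at least $u_1-1$. The exponential tails conclude.
\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $\om,\om'$ be independent with law $\phi$, and let $\ell=w_1-v_1\ge0$. The probability that there are vertex-disjoint paths, one open in $\om$ from $v$ to $w$ and one open in $\om'$ from $a$ to $a'$, is at most
\[
C\,\br{a-v}\,\br{a'-w}\,(1+\ell)^{-2}\,\e^{-\tau(w_1-v_1)-\tau(a'_1-a_1)} .
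\]
\end{lemma}

Estimates of this kind appear in \cite{CIL,OV19,DA}. We prove the uniform version above in Section~\ref{sec:wal}.

\section{A positive representation of covariances}\label{sec:rep}

\subsection{The jump identity}

A \emph{rooted graph} $\Gamma$ is a finite multigraph with a distinguished vertex $g$. Several vertices of an underlying graph may have been identified with $g$, and loops are discarded. We write $\Gamma/z$ for the graph obtained by identifying $z$ with $g$, and we set $M_x=\phi_\Gamma[x\lr g]$.

Let $F$ be a function of the partition into clusters, and let $F^z$ be its value after merging the clusters of $z$ and $g$. This merging removes a cluster exactly when $z\nlr g$. Hence $\phi_{\Gamma/z}[F]=\phi_\Gamma[(1+r\1_{z\lr g})F^z]/(1+rM_z)$, and therefore
\begin{equation}\label{eq:D}
D_zF:=\phi_\Gamma[F^z-F]+r\Cov(\1_{z\lr g},F)=(1+rM_z)\big(\phi_{\Gamma/z}[F]-\phi_\Gamma[F]\big).
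\end{equation}
We use two instances:
\[
\chi_{zx}=D_z\1_{x\lr g}=\phi_\Gamma[z\lr x\nlr g]+r\Cov(\1_{z\lr g},\1_{x\lr g}),
\qquad
\Lambda_{z,xy}=D_z\1_{x\lr y}.
\]
Both are non-negative, and $\chi$ is symmetric.

Let $e=\{v,z\}$ and $f=\{x,y\}$ be distinct edges of a graph $G$, and let $\Gamma$ be $G-e$ rooted at $v$. By \eqref{eq:ES} and \eqref{eq:D},
\begin{equation}\label{eq:covL}
\Cov_G(\om_e,\om_f)=\frac{pr}q\,\frac{\Var_G(\om_e)}{1+rM_z}\,\Lambda_{z,xy}\asymp\Lambda_{z,xy}.
\end{equation}

Now let $\{g,u\}$ be an edge of $\Gamma$. Let $\pi$ be the probability that it is open, and $\bar\pi=1-\pi$. Given its state, we obtain the rooted graph $\Gamma^-$ (edge deleted) or $\Gamma^+=\Gamma^-/u$. We use superscripts $\pm$ for quantities computed in these graphs. We write $\Delta X=X^+-X^-$ and $\Delta_x=\Delta M_x\ge0$. By \eqref{eq:D},
\begin{equation}\label{eq:Delta}
\Delta\phi[F]=D^-_uF/(1+rM^-_u).
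\end{equation}

\begin{lemma}[Jump identity]\label{lem:jump}
Let $\alpha_z=r\pi\bar\pi\Delta_z/(1+rM_u^-)\ge0$. Then
\[
D_zF=\pi D^+_zF+\bar\pi D^-_zF+r\pi\bar\pi\,\Delta_z\,\Delta\phi[F]
=\pi D^+_zF+\bar\pi D^-_zF+\alpha_zD^-_uF .
\]
\end{lemma}

\begin{proof}
Condition on the edge in the definition of $D_zF$, using the law of total covariance. Then apply \eqref{eq:Delta}.
\end{proof}

For $p<p_c$, connection probabilities converge along finite exhaustions of any subgraph of $\Z^2$. So the identities above, and Lemma~\ref{lem:GHS} below, extend to infinite subgraphs in which finitely many vertices have been identified with the root.

\subsection{Bounds valid for all cluster weights}

Let $p<p_c$, and let $e,f$ be edges of a subgraph $G$ of $\Z^2$. Couple $\phi_G[\,\cdot\mid\om_e=0]\le\phi_G[\,\cdot\mid\om_e=1]$ by revealing the cluster of $e$ in the larger configuration. Away from this cluster the two configurations can be taken equal. Therefore
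\begin{equation}\label{eq:crude}
\Cov_G(\om_e,\om_f)\le C\phi[\text{an endpoint of $e$ is connected to an endpoint of $f$}].
\end{equation}

The next lemma reduces spin correlations to energy correlations in slit domains. For $k,l\ge0$, let
\[
u_k=(-k,0),\quad e_k=\{u_{k+1},u_k\},\qquad u'_l=(n+l,0),\quad f_l=\{u'_l,u'_{l+1}\}.
\]
Let $G_{k,l}$ be the dual lattice with the edges $e^*_{k'}$, $k'>k$, and $f^*_{l'}$, $l'>l$, removed. The edges $e_k^*$ and $f_l^*$ are vertical, at distance $n+k+l+1$, and no edge between them has been removed.

\begin{lemma}\label{lem:slit}
For $p>p_c$, $\ \Sp(n)\le C\sum_{k,l\ge0}\Cov_{G_{k,l}}(\om_{e^*_k},\om_{f^*_l})$, where the covariances are taken at parameter $p^*$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a large box whose boundary is identified with the root, and let $x=(n,0)$. By \eqref{eq:S}, $\Sp(n)\le\max(1,1/r)\lim\chi_{0x}$ as the box increases to $\Z^2$.

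Let $\Gamma_k$ be $\Gamma$ with all the $u_{k'}$, $k'>k$, identified with the root. Identifying the whole ray with the root increases $M_x$ at least as much as identifying only $0$. We do so one vertex at a time, starting from the boundary. Then \eqref{eq:D} gives $\chi^\Gamma_{0x}\le q\sum_k\chi^{\Gamma_k}_{u_kx}$. We use the symmetry of $\chi$ and repeat the argument with the other ray. With the obvious notation,
\[
\chi^\Gamma_{0x}\le q^2\sum_{k,l}\chi^{\Gamma_{k,l}}_{u_ku'_l}.
\]
In $\Gamma_{k,l}$, the edges $e_k$ and $f_l$ join $u_k$ and $u'_l$ to the root. By \eqref{eq:ES},
\[
\Cov(\om_{e_k},\om_{f_l})=\tfrac{pr}q\Var(\om_{f_l})\big(M_{u_k}^{\Gamma_{k,l}/u'_l}-M_{u_k}^{\Gamma_{k,l}-f_l}\big)\ge c\,\chi^{\Gamma_{k,l}}_{u_ku'_l}.
\]
By duality, this covariance is that of $e_k^*$ and $f_l^*$ in a finite part of $G_{k,l}$. We pass to the limit by dominated convergence, using \eqref{eq:crude}.
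\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
Any two edges have a strictly positive covariance. To see this, apply \eqref{eq:total}, conditioning the rest of a cycle through them to be open and all other edges touching the cycle to be closed. By \eqref{eq:super}, it follows that
\begin{equation}\label{eq:move}
\text{moving $e$ and $f$ by bounded distances changes $\Cov(\om_e,\om_f)$ by a bounded factor.}
\end{equation}
With duality, this gives $\En_p(n)\asymp\En_{p^*}(n)$. Also by \eqref{eq:super}, $\En(n+n')\ge\En(n)\En(n')/\En(0)$. So $m$ exists, and
\begin{equation}\label{eq:Fekete}
\En(n)\le\En(0)\e^{-mn}.
\end{equation}

Let $p<p_c$. The upper bound on $\En$ follows from \eqref{eq:crude}. For the lower bound, use \eqref{eq:covL} and drop the covariance in \eqref{eq:D}, which is non-negative. This gives
\[
\En(n)\ge c\,\phi\big[(0,0)\lr(n,0),\ (0,1)\lr(n,1),\ (0,0)\nlr(0,1)\big].
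\]
The right-hand side is of order $n^{-2}\e^{-2\tau n}$, by the main estimate of \cite{DA} for two clusters.

Let $p>p_c$. Two applications of \eqref{eq:super}, with edges incident to $0$ and to $x$, give $\Cov(\1_{0\lr\infty},\1_{x\lr\infty})\ge c\,\En(n)$. The upper bound on $\Sp$ follows from Lemma~\ref{lem:slit} and \eqref{eq:crude}.
\end{proof}

\subsection{A monotonicity property for $q\le2$}

For $q=2$, the next lemma follows from the inequality of Griffiths, Hurst and Sherman \cite{GHS}. We know of no published reference for non-integer $q$, so we give a proof.

\begin{lemma}\label{lem:GHS}
Let $1<q\le2$. For every rooted graph, every edge $\{g,u\}$ and all vertices $x,y$,
\begin{equation}\label{eq:GHS}
\chi^+_{xy}+r\bar\pi\Delta_x\Delta_y\le\chi_{xy}\le\chi^-_{xy}.
\end{equation}
Consequently, for $x,y\ne g$,
\begin{equation}\label{eq:GHS2}
\chi_{xy}\le P^{\Gamma\setminus g}_{xy},\qquad M_y\le\sum_{\{g,u\}\in E(\Gamma)}P^{\Gamma\setminus g}_{uy}.
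\end{equation}
\end{lemma}

\begin{proof}
Let $Y=\1_{x\lr y\nlr g}+r\1_{x\lr y\lr g}$, so that $\chi_{xy}=\phi[Y]-rM_xM_y$. Define
\[
W_{xyz}=D_zY-rM_x\chi_{yz}-rM_y\chi_{xz}.
\]
By \eqref{eq:Delta},
\begin{equation}\label{eq:W}
\Delta\chi_{xy}+r\Delta_x\Delta_y=\Delta\phi[Y]-rM^-_x\Delta_y-rM_y^-\Delta_x=\frac{W^-_{xyu}}{1+rM_u^-}.
\end{equation}

We show by induction on the number of edges that $W_{xyz}\le0$ for all $x,y,z$. If one of the three vertices is the root, then $W_{xyz}=0$. Otherwise, if the root has no edge,
\[
W_{xyz}=\phi[Y^z-Y]=(q-2)\,\phi[x\lr y\lr z]\le0 .
\]
If the root has an edge $\{g,u\}$, apply Lemma~\ref{lem:jump} to $D_zY$, $\chi_{yz}$ and $\chi_{xz}$. This gives
\[
W_{xyz}=\pi W^+_{xyz}+\bar\pi W^-_{xyz}+r\pi\bar\pi\Big[\Delta_z\big(\Delta\phi[Y]-rM_x\Delta_y-rM_y\Delta_x\big)+\Delta_x\Delta\chi_{yz}+\Delta_y\Delta\chi_{xz}\Big].
\]
We have $M\ge M^-$. So, by \eqref{eq:W} and the induction hypothesis for $\Gamma^-$, each of the three terms in the bracket is non-positive. This completes the induction.

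Thus $\Delta\chi_{xy}\le-r\Delta_x\Delta_y$. Lemma~\ref{lem:jump} gives $\chi_{xy}=\pi\chi_{xy}^++\bar\pi\chi_{xy}^-+r\pi\bar\pi\Delta_x\Delta_y$, and \eqref{eq:GHS} follows. To obtain \eqref{eq:GHS2}, delete the edges of the root one at a time. Each deletion increases $\chi_{xy}$, and it decreases $M_y$ by $\pi\Delta_y\le\chi^-_{uy}$.
\end{proof}

\subsection{Histories}

Let $G$ be a finite graph, or a subgraph of $\Z^2$ with $p<p_c$. Root it at $v$, and call another vertex $z$ the \emph{mark}. Fix a rule that selects an edge $\{g,u\}$ at the root of any rooted graph. From the pair $(\Gamma,z)$ we allow three steps:
\[
(\Gamma^+,z)\ \text{with weight }\pi,\qquad
(\Gamma^-,z)\ \text{with weight }\bar\pi,\qquad
(\Gamma^-,u)\ \text{with weight }\alpha_z .
\]
The last step is called a \emph{jump}. A \emph{history} $h$ is a finite sequence of steps, and its weight $\nu(h)$ is the product of their weights. It is \emph{complete} if the root has no edge left.

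We write $z(h)$ for the final mark and $C(h)$ for the set of vertices identified with the root. A superscript $h$ refers to the final rooted graph. Histories in which the mark is absorbed by the root contribute nothing below, and we discard them. On histories without jumps, $\nu$ is given by the law of the usual exploration of $\cC_v$.

Let $\Phi\ge0$ be a bounded increasing function of the vertex set of $\cC_v$. Let $\bar\Phi$ be its conditional expectation given the revealed edges.

\begin{lemma}[Domination by independent particles]\label{lem:dom}
Let $1<q\le2$, and let $x,y$ be vertices.
\begin{enumerate}
\item[(i)] If no history in the set $\mathcal T$ extends another one, then
\[
\sum_{h\in\mathcal T}\nu(h)\,\chi^h_{z(h)x}\,\Phi(C(h))\le\chi_{zx}\,\phi_G[\Phi].
\]
\item[(ii)] For an incomplete history $h$, let $\mathrm{loss}(h)=\pi\,(\chi_{z(h)x}-\chi^+_{z(h)x})\,\Delta\bar\Phi\ge0$, computed for the step following $h$. Then $\sum_h\nu(h)\,\mathrm{loss}(h)\le\chi_{zx}\,\phi_G[\Phi]$.
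\item[(iii)] $\displaystyle\Lambda_{z,xy}=\sum_{h\ \mathrm{complete}}\nu(h)\big(\1_{y\in C(h)}\chi^h_{z(h)x}+\1_{x\in C(h)}\chi^h_{z(h)y}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\chi_{zx}=\pi\chi^+_{zx}+\bar\pi\chi^-_{zx}+\alpha_z\chi^-_{ux}$ and $\bar\Phi=\pi\bar\Phi^++\bar\pi\bar\Phi^-$. Hence
\[
\chi_{zx}\bar\Phi=\pi\chi^+_{zx}\bar\Phi^++\bar\pi\chi^-_{zx}\bar\Phi^-+\alpha_z\chi^-_{ux}\bar\Phi^-+\pi(\chi_{zx}-\chi^+_{zx})\Delta\bar\Phi .
\]
The last term is non-negative, by \eqref{eq:GHS} and positive association. Iterating this identity proves (ii). It also proves (i), because $\bar\Phi\ge\Phi(C(h))$ after the history $h$.

For finite $G$, (iii) follows by iterating Lemma~\ref{lem:jump}: when the root has no edge, \eqref{eq:D} shows that $\Lambda^h_{z(h),xy}$ is the expression in brackets. Combined with (i), this yields the Lebowitz-type bound
\[
\Lambda_{z,xy}\le\chi_{zx}M_y+\chi_{zy}M_x .
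\]
This bound passes to infinite graphs. For infinite $G$, stop the iteration after $k$ steps. By the bound just proved and (i), incomplete histories contribute at most $(\chi_{zx}+\chi_{zy})\,\phi[|\cC_v|\ge k/4]$, which tends to $0$.
\end{proof}

\section{Entropic repulsion for $q\le2$}\label{sec:repulsion}

In this section $1<q\le2$ and $p<p_c$. We prove the following.

\begin{proposition}\label{prop:upper}
Let $G$ be a subgraph of $\Z^2$ containing every edge that has an endpoint in $\{0<u_1<n\}$. Let $e$ and $f$ be vertical edges of $G$ of abscissae $0$ and $n$. Then
\[
\Cov_G(\om_e,\om_f)\le Cn^{-2}\e^{-2\tau n},
\]
where $C$ does not depend on $G$, $e$ or $f$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:KW}]
The lower bounds are in Proposition~\ref{prop:general}. The upper bound on $\En$ is Proposition~\ref{prop:upper} with $G=\Z^2$, together with duality when $p>p_c$. The upper bound on $\Sp$ follows by applying Proposition~\ref{prop:upper} to each term in Lemma~\ref{lem:slit}.
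\end{proof}

\subsection{The renewal structure}

Fix $n\ge3$ and $f=\{x,y\}$.

\begin{definition}
A \emph{state} is a triple $\sigma=(G,v,z)$ such that:
\begin{itemize}
\item $G$ is a subgraph of $\Z^2$, and $v\ne z$ are vertices of $G$ with $z_1\le v_1\le n-2$;
\item $G$ contains every edge with an endpoint in $\{v_1<u_1<n\}$.
\end{itemize}
We write $\Lambda(\sigma)$ for $\Lambda_{z,xy}$ computed in $G$ rooted at $v$.
\end{definition}

We use the rule that selects an edge $\{g,u\}$ with $u_1$ minimal, ties being broken lexicographically. \emph{Stage $j$} of a history ends at the first time when no edge joins the root to $H_j=\{u_1\le j\}$. At that time, the revealed set is the cluster of $v$ inside $H_j$.

Call $j\in(v_1,n-2]$ a \emph{renewal} if, at the end of stage $j$, the revealed set has exactly one vertex $v'$ of abscissa $j$. The root then has a single edge, namely $\{v',v'^+\}$. The history has therefore reached a new state $\sigma'=(G',v',z')$, from which it continues by the same rule. We call $v'$ the \emph{tip}.

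A \emph{block} is the part of a history between two successive renewals, or between the start and the first renewal. It is \emph{active} if it contains a jump. Define
\[
\cK(\sigma,\sigma')=\e^{\tau(v'_1-v_1)+\tau(z'_1-z_1)}\sum_h\nu(h).
\]
The sum is over the histories from $\sigma$ that stop at the end of their first active block, in the state $\sigma'$. Let $\cG=\sum_{k\ge0}\cK^k$. We write $\cK(\sigma;v',z')$ and $\cG(\sigma;v',z')$ for the sums of these kernels over $G'$.

Let $\cR(\sigma)$ be $\e^{\tau(2n-v_1-z_1)}$ times the contribution to Lemma~\ref{lem:dom}(iii) of the histories with no active block. Cutting each history at the end of its last active block gives
\begin{equation}\label{eq:renewal}
\e^{\tau(2n-v_1-z_1)}\Lambda(\sigma)=\sum_{\sigma'}\cG(\sigma,\sigma')\,\cR(\sigma').
\end{equation}

The mark may be hidden behind the revealed cluster. We measure how easily it escapes by
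\[
\varrho_\sigma(a)=\phi_{G\setminus v}[z\lr a\text{ inside }H_{v_1}],\qquad
b(\sigma)=\e^{\tau(v_1-z_1)}\sum_{a:\,a_1=v_1}\br{a-v}\,\varrho_\sigma(a).
\]
Since $\e^{\tau(v_1-z_1)}\varrho_\sigma(a)\le\widehat P(a-z)$, the bound \eqref{eq:two} gives
\begin{equation}\label{eq:b}
b(\sigma)\le C\br{z-v}.
\end{equation}

\begin{lemma}\label{lem:kernels}
Let $u=v'-v$ with $u_1\ge1$. Then
\begin{align}
\cG(\sigma;v',z')&\le C(1+u_1)^{-1}\e^{-cs(u)}\,\e^{-c|z'-v'|},\label{eq:G}\\
\cK(\sigma;v',z')&\le C\big[b(\sigma)(1+u_1)^{-2}+\e^{-cu_1}\big]\e^{-c|z'-v'|},\label{eq:K}\\
\cR(\sigma)&\le C\br{z-v}\min\big\{(1+n-v_1)^{-2},\,\e^{-cs(y-v)}\big\}.\label{eq:R}
\end{align}
\end{lemma}

\begin{proof}
Consider a single active block. Suppose that it starts after a history $h$ with tip $w$ (or at the start, with $w=v$), and that it ends with tip $v'$ and mark $z'$. The mark was placed during the block, so it is a neighbour of a vertex revealed in the block, possibly $w$. The block also has no renewal before its end. So the set that it reveals realizes $\cE(w,v',z')$.

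At the end of the block, $\chi_{z'z'}\ge1-M_{z'}\ge(1-p)^4$. We apply Lemma~\ref{lem:dom}(i) from the beginning of the block, with $z'$ in the role of $x$. By Lemma~\ref{lem:block}, the total weight of such blocks is at most
\begin{equation}\label{eq:oneblock}
C\,\chi^h_{z(h)z'}\;\e^{-\tau(v'_1-w_1)}\,\e^{-c|v'-w|-c|z'-v'|}.
\end{equation}

\emph{Proof of \eqref{eq:G}.} Apply \eqref{eq:oneblock} to the last block, and sum over the histories $h$ that precede it. By Lemma~\ref{lem:dom}(i) and \eqref{eq:GHS2}, the sum of $\nu(h)\chi^h_{z(h)z'}$ over those with tip $w$ is at most $\phi[z\lr z']\,\phi[v\lr w]$. Hence
\[
\cG(\sigma;v',z')\le C\,\widehat P(z'-z)\sum_w\widehat P(w-v)\,\e^{-c|v'-w|-c|z'-v'|}.
\]
Since $z'_1-z_1\ge u_1-|z'-v'|$, the claim follows from \eqref{eq:two}.

\emph{Proof of \eqref{eq:K}.} If $z'_1\le v_1$, then $|z'-v'|\ge u_1$, and the claim follows from \eqref{eq:G} with a smaller $c$. Assume now that $z'_1>v_1$.

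The history $h$ preceding the active block has no jump. So $z(h)=z$, and $\nu(h)$ is a probability for the ordinary exploration of $\cC_v$. By \eqref{eq:GHS2}, $\chi^h_{zz'}\le P^{G\setminus C(h)}_{zz'}$.

In the graph $G\setminus C(h)$, reveal the cluster of $z$ inside $H_{v_1}$ and take it as a root. The second inequality of \eqref{eq:GHS2} and monotonicity in the graph give
\[
P^{G\setminus C(h)}_{zz'}\le\sum_{a:\,a_1=v_1}\varrho_\sigma(a)\,\phi\big[a^+\lr z'\text{ avoiding }C(h)\big].
\]
The set $C(h)$ contains an open path from $v$ to $w$. The existence of two disjoint open paths is an increasing event, so we may replace $\phi_G$ by $\phi$ and apply Lemma~\ref{lem:disjoint}. Summing over the histories $h$ without jumps and with tip $w$, we get
\begin{equation}\label{eq:excursion}
\e^{\tau(w_1-v_1)+\tau(z'_1-z_1)}\sum_h\nu(h)\,\chi^h_{zz'}\le C\,b(\sigma)\,\br{z'-w}\,(1+w_1-v_1)^{-2}.
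\end{equation}
Multiplying by the remaining factors in \eqref{eq:oneblock} and summing over $w$ gives \eqref{eq:K}.

\emph{Proof of \eqref{eq:R}.} Let $h$ be the history up to the last renewal, and let $w$ be its tip. If there is no renewal, let $h$ be empty and $w=v$. The history $h$ has no jump. By Lemma~\ref{lem:dom}(i), the remainder of the history contributes at most
\[
\chi^h_{zx}\,\phi[\cE(w,y,x)]+\chi^h_{zy}\,\phi[\cE(w,x,y)].
\]
Each term is bounded by \eqref{eq:oneblock}, with $(v',z')$ equal to $(y,x)$ or $(x,y)$. So the two preceding computations apply, and we conclude with \eqref{eq:b}.
\end{proof}

\subsection{Encounters are rare}

Define
\begin{gather*}
\gamma(u)=\sup\frac1{\br{z-v}}\sum_{z'}\cG(\sigma;v+u,z')\,\br{z'-v-u},\qquad S(L)=\sum_{u:\,0\le u_1\le L}\gamma(u),\\
B(L)=\sup\frac1{\br{z-v}}\sum_{\sigma':\,v'_1-v_1\le L}\cG(\sigma,\sigma')\,b(\sigma').
\end{gather*}
The suprema are over all $n$ and all states $\sigma$. On $\{u_1=0\}$ we have $\gamma(u)=\1_{u=0}$. By \eqref{eq:G} and \eqref{eq:b},
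\begin{equation}\label{eq:apriori}
\gamma(u)\le C(1+u_1)^{-1}\e^{-cs(u)},\qquad S(L)\le C\sqrt L,\qquad B(L)\le CS(L).
\end{equation}
Two independent walks meet of the order of $\sqrt L$ times in $L$ steps. The next lemma is the point at which we do better than this.

\begin{lemma}\label{lem:rare}
There is $\delta\in(0,\frac12)$ such that $B(L)\le CL^{1/2-\delta}$ for all $L\ge1$.
\end{lemma}

\begin{proof}
Let $\bar x,\bar y$ be two vertices of abscissa $n-1$. We apply Lemma~\ref{lem:dom}(ii) with $\bar x$ in the role of $x$, and with $\Phi=\1_{\bar y\in\cC_v}$.

Consider a history $h$ ending at a renewal, in the state $\sigma'$. Write $P'=P^{G'\setminus v'}$. The next step reveals the only edge of the root, so $\pi=t$. Moreover $M^-_a=0$ and $M^+_a=P'_{av'^+}$ for every $a\ne v'$ in $G'$. By \eqref{eq:GHS},
\[
\mathrm{loss}(h)\ge rt(1-t)\,P'_{z'v'^+}\,P'_{v'^+\bar x}\,P'_{v'^+\bar y}.
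\]
Sum over $\bar x$ and $\bar y$. The graph $G'\setminus v'$ contains the strip $[v'_1+1,n-1]\times\Z$. So, by Lemma~\ref{lem:strip}, the last two factors sum to at least $c\,\e^{-2\tau(n-v'_1)}$. On the other hand, $\sum_{\bar x,\bar y}\chi_{z\bar x}M_{\bar y}\le C\e^{-\tau(2n-z_1-v_1)}$. Keeping only the histories that end with an active block, we obtain
\begin{equation}\label{eq:repulsion}
\sum_{\sigma'\ne\sigma}\cG(\sigma,\sigma')\,\e^{\tau(v'_1-z'_1)}\,P'_{z'v'^+}\le C .
\end{equation}

Let $R\ge1$. We split the sum defining $b(\sigma')$ according to whether $|a-v'|\le R$. By FKG, $P'_{z'v'^+}\ge t^{1+|a-v'|}\varrho_{\sigma'}(a)$. So, by \eqref{eq:repulsion}, the terms with $|a-v'|\le R$ contribute at most $C\e^{CR}$ to $B(L)$.

Now consider the terms with $|a-v'|>R$. If $|z'-v'|\le R/4$, then $s(a-z')\ge|a-v'|/2$, and by \eqref{eq:two} these terms add up to at most $C\e^{-cR}$. If $|z'-v'|>R/4$, we bound them by \eqref{eq:b}, and \eqref{eq:G} provides a factor $\e^{-cR}$. In both cases, summing \eqref{eq:G} over $v'$ shows that their contribution to $B(L)$ is at most $C\e^{-cR}\sqrt L$.

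Finally, the term $\sigma'=\sigma$ is bounded by \eqref{eq:b}. Thus $B(L)\le C\e^{CR}+C\e^{-cR}\sqrt L$. Take $R$ to be a small multiple of $\log L$.
\end{proof}

\subsection{The bootstrap}

\begin{lemma}\label{lem:boot}
We have $\gamma(u)\le C(1+u_1)^{-2}$ and $\sum_u\gamma(u)<\infty$.
\end{lemma}

\begin{proof}
For a state $\tilde\sigma$ with tip $\tilde v$, put
\[
\kappa_{\tilde\sigma}(u')=\sum_{z'}\cK(\tilde\sigma;\tilde v+u',z')\,\br{z'-\tilde v-u'}.
\]
By \eqref{eq:K} and \eqref{eq:G},
\begin{equation}\label{eq:kappa}
\kappa_{\tilde\sigma}(u')\le C\min\big\{b(\tilde\sigma)(1+u'_1)^{-2}+\e^{-cu'_1},\ \e^{-cs(u')}\big\}.
\end{equation}

Let $u_1=L$ be large. A term of $\cG(\sigma;v+u,\cdot)$ is a sequence of $\cK$-transitions. For each integer $k\in[L/4,L/2]$, exactly one transition goes from abscissa at most $v_1+k$ to abscissa larger than $v_1+k$. A transition with displacement $u'$ plays this role for at most $u'_1$ values of $k$. Averaging over $k$, we get
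\begin{equation}\label{eq:cut}
\sum_{z'}\cG(\sigma;v+u,z')\,\br{z'-v-u}\le
C\sum_{\tilde\sigma:\,\tilde v_1-v_1\le L/2}\cG(\sigma,\tilde\sigma)\sum_{u':\,u'_1\le L}\frac{u'_1}L\,\kappa_{\tilde\sigma}(u')\,\gamma(u''),
\end{equation}
where $u''=u-(\tilde v-v)-u'$. We divide by $\br{z-v}$ and split the right-hand side in two.

\emph{Terms with $u''_1\ge L/4$.} Bound $\gamma(u'')$ by $U(L/4):=\sup_{w_1\ge L/4}\gamma(w)$. For each $\ell$, at most $C\sqrt{1+\ell}\,\log^2L$ points $u'$ satisfy $u'_1=\ell$ and $s(u')\le\log^2L$. By \eqref{eq:kappa}, the other points contribute at most $C/L$ in total. Therefore
\[
\sum_{u':\,u'_1\le L}\frac{u'_1}L\,\kappa_{\tilde\sigma}(u')\le C\big(b(\tilde\sigma)L^{-1/2}+L^{-1}\big)\log^2L .
\]
By Lemma~\ref{lem:rare} and \eqref{eq:apriori}, these terms contribute at most
\[
C\big(B(L)L^{-1/2}+S(L)L^{-1}\big)(\log^2L)\,U(L/4)\le CL^{-\delta/2}\,U(L/4).
\]

\emph{Terms with $u''_1<L/4$.} Here $u'_1\ge L/4$, so $\kappa_{\tilde\sigma}(u')\le Cb(\tilde\sigma)L^{-2}+C\e^{-cL}$. The sum of $\gamma(u'')$ over $u'$ is at most $S(L)$.

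Altogether, for $u_1=L$,
\begin{equation}\label{eq:boot}
\gamma(u)\le CL^{-\delta/2}\,U(L/4)+C\,B(L)S(L)L^{-2}+C\e^{-cL}.
\end{equation}

Suppose that $\gamma(u)\le C(1+u_1)^{-\beta}$ for all $u$. By \eqref{eq:apriori} this holds for $\beta=1$. Using the factor $\e^{-cs(u)}$ in \eqref{eq:apriori} as above, we get $\sum_{u:\,u_1=\ell}\gamma(u)\le C\ell^{1/2-\beta}\log^2\ell$ for $\ell\ge2$.
\begin{itemize}
\item If $\beta\le3/2$, then $S(L)\le CL^{3/2-\beta}\log^3L$. By \eqref{eq:boot} and Lemma~\ref{lem:rare}, we may replace $\beta$ by $\beta+\delta/2$.
\item If $\beta>3/2$, then $S$ is bounded, and so is $B$. By \eqref{eq:boot}, we may replace $\beta$ by $\min(\beta+\delta/2,2)$.
\end{itemize}
After finitely many iterations we reach $\beta=2$, and $S$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
We may assume that $n\ge3$. Let $e=\{v,z\}$ and $\sigma=(G-e,v,z)$. By \eqref{eq:covL}, \eqref{eq:renewal} and \eqref{eq:R},
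\[
\e^{2\tau n}\Cov_G(\om_e,\om_f)\le C\sum_{u:\,0\le u_1\le n}\gamma(u)\,\mathsf n(y-v-u),
\]
where $\mathsf n(w)=\min\{(1+w_1)^{-2},\e^{-cs(w)}\}$. Both $\gamma$ and $\mathsf n$ are summable over $\{w_1\ge0\}$, and both are bounded by $C(1+w_1)^{-2}$. Splitting the sum at $u_1=n/2$ gives the bound $Cn^{-2}$.
\end{proof}

\section{Pinning for $q>4$}\label{sec:pin}

By Proposition~\ref{prop:general}, it is enough to consider $p<p_c$.

\subsection{Reflection positivity}

Let $\theta$ be the reflection in the line $\{u_1=0\}$. Let $\mathcal A$ be the space of real local functions of the edges that have an endpoint of negative abscissa. Let $V:\mathcal A\to\mathcal A$ be the translation by one unit to the left. Put
\[
(F,F')=\phi[F\cdot\theta F'],\qquad\|F\|^2=(F,F).
\]
The following lemma adapts standard arguments \cite{GJ}. In the plane they also apply to non-integer $q\ge4$.

\begin{lemma}\label{lem:RP}
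Let $q\ge4$, $p<p_c$ and $F\in\mathcal A$.
\begin{enumerate}
\item[(i)] $0\le\|F\|^2\le\phi[F^2]$.
\item[(ii)] If $\phi[F]=0$, then $\|V^kF\|\le\e^{-mk}\|F\|$ for all $k\ge0$.
\item[(iii)] If the local event $Y$ depends on edges in $[-w+1,-1]\times\Z$, then $\|\1_YV^wF\|\le\|F\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The upper bound is the Cauchy--Schwarz inequality. For the lower bound, work in a symmetric rectangle with free boundary conditions. Condition on the edges of the line and contract the open ones, which leaves $N$ vertices on the line. The two halves induce non-crossing partitions $\xi,\xi'$ of these vertices. They interact only through the factor $q^{|\xi\vee\xi'|}$, so it suffices to show that this matrix is positive semi-definite.

Represent $\xi$ and $\xi'$ by link patterns on $2N$ points. Gluing the two patterns produces $\mathsf l=2|\xi\vee\xi'|+N-|\xi|-|\xi'|$ loops. So our matrix is diagonally congruent to $(\sqrt q^{\,\mathsf l})$. Write $\sqrt q=\e^\lambda+\e^{-\lambda}$ with $\lambda$ real. As in \cite{BKW}, assign to a link pattern the tensor product, over its arcs, of the vectors $\e^{\lambda/2}|{+}{-}\rangle+\e^{-\lambda/2}|{-}{+}\rangle$. The scalar product of two such tensors is $\sqrt q^{\,\mathsf l}$. Hence the matrix is a Gram matrix.

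(ii) By translation invariance, $V$ is symmetric for $(\cdot,\cdot)$. So $a_k=\|V^kF\|^2$ is log-convex, by Cauchy--Schwarz. The functions $2\|F\|_\infty\sum_e\om_e\pm F$ are increasing, where $e$ runs over the support of $F$. Therefore FKG, \eqref{eq:move} and \eqref{eq:Fekete} give
\[
a_k=\Cov(V^kF,\theta V^kF)\le C_F\,\En(2k)\le C_F\,\e^{-2mk}.
\]
A log-convex sequence with this bound satisfies $a_{k+1}\le\e^{-2m}a_k$ for every $k$.

(iii) Let $TF=\1_YV^wF$. Its adjoint $T^*$ has the same form, with $Y$ reflected in the line $\{u_1=-w/2\}$. Repeated use of Cauchy--Schwarz gives
\[
\|TF\|\le\|F\|^{1-2^{-k}}\,\big\|(T^*T)^{2^{k-1}}F\big\|^{2^{-k}}\le\|F\|^{1-2^{-k}}\,\|F\|_\infty^{2^{-k}}.
\]
Let $k\to\infty$.
\end{proof}

\subsection{Near the transition}

\begin{proof}[Proof of Theorem~\ref{thm:pin}(i)]
By monotonicity and Proposition~\ref{prop:general}, $\tau_c\le\tau(p)\le m(p)$. So we only need to show that $\limsup_{p\uparrow p_c}m(p)\le\tau_c$.

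Fix $\eps\in(0,1/8)$ and write $\phi^0=\phi^0_{p_c}$. For $L$ even and $w=\lfloor\eps L\rfloor$, consider the events
\begin{align*}
X&=\{[-L/2,-L/2+a]\times[0,L]\text{ has an open vertical crossing}\},\\
Y&=\{[-w+1,-1]\times[0,L]\text{ has an open horizontal crossing}\}.
\end{align*}
By the definition of $\tau_c$, some connection of bounded length $\ell$ inside a bounded box has probability greater than $\e^{-(\tau_c+\eps/2)\ell}$. Concatenating such connections with FKG, we can fix $a$ so that, for all large $L$,
\begin{equation}\label{eq:X}
\phi^0[X]>\e^{-(\tau_c+\eps)L}.
\end{equation}
Since $q>4$, we also have $\phi^0[Y]\to0$ as $L\to\infty$.

Consider the square $[-L/2,L/2]\times[0,L]$, with its left and right sides each wired and its other two sides free. By self-duality, it is crossed horizontally with probability at least some $c_0=c_0(q)>0$ \cite{BD}. On $X\cap\theta X$, condition on the leftmost crossing realizing $X$ and on the rightmost crossing realizing $\theta X$. By comparison of boundary conditions, these two paths are connected inside the square with probability at least $c_0$. Such a connection implies $Y\cap\theta Y$. By FKG, we conclude that
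\begin{equation}\label{eq:square}
\phi^0[X\cap Y\cap\theta X\cap\theta Y]>\tfrac{c_0}2\,\phi^0[X]^2 .
\end{equation}

Fix $L$ so large that \eqref{eq:X} holds and $\phi^0[Y]<c_0/8$. These two inequalities and \eqref{eq:square} are strict, and they involve only local events. Since $\phi_p\to\phi^0$ as $p\uparrow p_c$, all three hold for $\phi=\phi_p$ when $p<p_c$ is close enough to $p_c$.

For such $p$, write $\1_X=V^{w+k}F$, where $F\in\mathcal A$ is an indicator function and $k=L/2-a-w-1$. By Lemma~\ref{lem:RP},
\[
\sqrt{c_0/2}\;\phi[X]\le\|\1_Y\1_X\|\le\phi[X]\,\|\1_Y\|+\big\|V^k(F-\phi[F])\big\|
\le\sqrt{c_0/8}\;\phi[X]+\e^{-mk}\sqrt{\phi[X]}.
\]
Hence $\e^{-2mk}\ge\frac{c_0}8\phi[X]$. By \eqref{eq:X},
\[
\limsup_{p\uparrow p_c}m(p)\le\frac{(\tau_c+\eps)L+\log(8/c_0)}{L-2a-2w-2}.
\]
Let $L\to\infty$, and then $\eps\to0$.
\end{proof}

\subsection{Large cluster weights}

In this subsection all constants are absolute. Put $a=p/(q(1-p))$ and $\zeta=a\sqrt q$. Then $t=a/(1+a)$, and $p<p_c$ means that $\zeta<1$.

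\begin{lemma}\label{lem:ladder}
For $p<p_c$, $\ \e^{-m}\ge(1-\phi[\om_e])^2\,t^2(1+rt)\,\dfrac{1-t}{(1+t)^2}$.
\end{lemma}

\begin{proof}
Consider the ladder $[0,n]\times\{0,1\}$. By FKG, its $2n+6$ boundary edges are all closed with probability at least $(1-\phi[\om_e])^{2n+6}$. By \eqref{eq:total}, $\En(n)$ is at least this probability times the covariance of the two extreme rungs in the ladder.

Let $y_k$ be the probability that $(k,0)\lr(k,1)$ in the ladder $[0,k]\times\{0,1\}$, given $\om_e$. Thus $y_0=\om_e$. The series and parallel laws give $y_{k+1}=\psi(t^2y_k)$, where
\[
\psi(y)=\frac{t+y+(q-2)ty}{1+rty},\qquad\psi'(y)=\frac{(1-t)(1+rt)}{(1+rty)^2}.
\]
For $y\le t^2$ we have $rty\le qt^3\le t$. So the two values of $y_n$ differ by at least $[t^2(1+rt)(1-t)/(1+t)^2]^n$. We conclude with \eqref{eq:ES}.
\end{proof}

\begin{lemma}\label{lem:Peierls}
There is $\zeta_0>0$ such that, if $\zeta\le\zeta_0$, then $\phi[0\lr(n,0)]\le a^n(1+C\zeta)^{n+1}$ for all $n\geq1$.
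\end{lemma}

\begin{proof}
Let $H$ be a connected subgraph containing $0$ and $(n,0)$, with $N$ vertices and $E$ edges. Comparing the configurations in which $\cC_0=H$ with those in which all vertices of $H$ are isolated gives $\phi[\cC_0=H]\le a^Eq^{E-N+1}$. The graph $H$ has at most $N-1$ horizontal edges and at most $N-n-1$ vertical edges. Hence $E-N+1\le(E-n)/2$, and
\[
\phi[\cC_0=H]\le a^n\zeta^{E-n}.
\]

Consider the $n$ columns of horizontal edges between $0$ and $(n,0)$. Cut $H$ at those columns that contain exactly one of its edges. This splits $H$ into at most $n+1$ connected pieces. A piece spanning $j$ of the columns has $j+k$ edges, where $k\ge j$, and these numbers $k$ add up to $E-n$. Given its entry vertex, there are at most $C^k$ choices for such a piece together with its exit vertex. So, with weight $\zeta^k$, all pieces have total weight at most $1+C\zeta$ when $\zeta$ is small. Summing over sequences of pieces with total span $n$ gives at most $(1+C\zeta)^{n+1}$.
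\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pin}(ii)]
Suppose first that $\zeta\le\zeta_0$, where $\zeta_0$ is small. By Lemma~\ref{lem:Peierls}, $\e^{-\tau}\le a(1+C\zeta)$ and $\phi[\om_e]\le Ca$. Moreover $a\le\zeta$ and $rt\ge\sqrt q\,\zeta/4$. So Lemma~\ref{lem:ladder} gives
\[
\e^{2\tau-m}\ge(1+\sqrt q\,\zeta/4)(1-C\zeta).
\]
We may assume that $C\zeta_0\le1/2$. The right-hand side then exceeds $1$ as soon as $\sqrt q>8C$.

Suppose now that $\zeta_0<\zeta<1$. By duality and monotonicity, $\phi[\om_e]\le1/2$. So Lemma~\ref{lem:ladder} gives $\e^{-m}\ge c\,qa^3\ge c\,\zeta_0^3/\sqrt q$. On the other hand, $\e^{-2\tau}\le\e^{-2\tau_c}\le C/q$ by \eqref{eq:tauc}. Hence $m<2\tau$ for large $q$.
\end{proof}

\section{Two directed random walks avoiding each other}\label{sec:wal}

\begin{proof}[Proof of Lemma~\ref{lem:disjoint}]
We may assume that $\ell$ is large, that $|a-v|$ and $|a'-w|$ are at most $\sqrt\ell$, and that $w-v$ and $a'-a$ lie in $\cY$. In all other cases the claim follows by multiplying the two bounds \eqref{eq:two}.

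Apply Theorem~\ref{thm:OZ} to both clusters, and condition on the four end pieces. Up to an error $C\e^{-c\sqrt\ell}$, their displacements are at most $\sqrt\ell$. The junctions then form two independent directed walks. They start from given points $o,o'$ and must visit given points $d,d'$.

Suppose that both walks visit the same abscissa. Then each cluster has a single vertex on that vertical line. Two disjoint paths crossing a strip cannot exchange their vertical order. So the difference of the heights of the walks is non-zero at every common abscissa, and its sign is constant. We claim that this event, together with the visits to $d$ and $d'$, has probability at most
\begin{equation}\label{eq:walks}
C(1+|o-o'|)(1+|d-d'|)\,\ell^{-2}.
\end{equation}
Integrating \eqref{eq:walks} over the end pieces proves the lemma.

Let $k=\lfloor\eps\ell\rfloor$ with $\eps$ small. Up to an error $C\e^{-c\ell}$, each walk makes more than $2k$ steps before reaching its target, and any $k$ consecutive ones among these steps advance by at most $\ell/10$. Split each walk into its first $k$ steps, its last $k$ steps, and a middle part. The middle part joins two prescribed points whose abscissae differ by at least $\ell/2$. By the local limit theorem, its total weight is at most $C\ell^{-1/2}$. The two middle parts thus contribute $C\ell^{-1}$. What remains are four independent unconditioned walks of $k$ steps: two start from $o,o'$, and two are read backwards from $d,d'$.

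Consider the first two. Their common abscissae form a renewal process with exponential tails. Up to an exponentially small error, they have at least $ck$ common abscissae. The differences of heights at these abscissae form a symmetric, non-degenerate random walk with exponential tails. Its initial value has mean modulus at most $C(1+|o-o'|)$. By the ballot estimate \cite[Section 5.1]{LL}, it keeps a constant sign during $ck$ steps with probability at most $C(1+|o-o'|)\ell^{-1/2}$. The same bound holds for the backward walks, with $d,d'$ in place of $o,o'$. The product of the three bounds is \eqref{eq:walks}.
\end{proof}

\begin{thebibliography}{DGHMT21}

\bibitem[AK26]{AK} Y. Aoun and K. Khettabi, \emph{Non-perturbative finite connectivities in supercritical Bernoulli percolation on $\Z^d$ with $d\ge3$}, arXiv:2610.08682.

\bibitem[Ale98]{Ale} K. S. Alexander, \emph{On weak mixing in lattice models}, Probab. Theory Related Fields 110 (1998).

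\bibitem[BD12]{BD} V. Beffara and H. Duminil-Copin, \emph{The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$}, Probab. Theory Related Fields 153 (2012).

\bibitem[BF85]{BF} J. Bricmont and J. Fr\"ohlich, \emph{Statistical mechanical methods in particle structure analysis of lattice field theories. II}, Comm. Math. Phys. 98 (1985).

\bibitem[BKW76]{BKW} R. J. Baxter, S. B. Kelland and F. Y. Wu, \emph{Equivalence of the Potts model or Whitney polynomial with an ice-type model}, J. Phys. A 9 (1976).

\bibitem[CIL10]{CIL} M. Campanino, D. Ioffe and O. Louidor, \emph{Finite connections for supercritical Bernoulli bond percolation in 2D}, Markov Process. Related Fields 16 (2010).

\bibitem[CIV08]{CIV} M. Campanino, D. Ioffe and Y. Velenik, \emph{Fluctuation theory of connectivities for subcritical random cluster models}, Ann. Probab. 36 (2008).

\bibitem[CZ92]{CZ} L. Chim and A. B. Zamolodchikov, \emph{Integrable field theory of the $q$-state Potts model with $0<q<4$}, Internat. J. Modern Phys. A 7 (1992).

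\bibitem[D'A24]{DA} L. D'Alimonte, \emph{Entropic repulsion and scaling limit for a finite number of non-intersecting subcritical FK interfaces}, Electron. J. Probab. 29 (2024), arXiv:2307.14767.

\bibitem[DC98]{DC} G. Delfino and J. L. Cardy, \emph{Universal amplitude ratios in the two-dimensional $q$-state Potts model and percolation from quantum field theory}, Nuclear Phys. B 519 (1998).

\bibitem[DG26]{DG} L. D'Alimonte and L. Gassmann, \emph{Analyticity of the correlation length in subcritical FK-percolation and Potts models}, arXiv:2610.23843.

\bibitem[DGHMT21]{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion, \emph{Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem[DGO26]{DGO} M. Dober, A. Glazman and S. Ott, \emph{Discontinuous transition in 2D Potts: II. Wetting and Brownian watermelon}, arXiv:2604.21669.

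\bibitem[FH26]{FH} A. Fribergh and A. Hammond, \emph{Mass gap for finite connections in supercritical percolation}, arXiv:2611.31981.

\bibitem[GHS70]{GHS} R. B. Griffiths, C. A. Hurst and S. Sherman, \emph{Concavity of magnetization of an Ising ferromagnet in a positive external field}, J. Math. Phys. 11 (1970).

\bibitem[GJ87]{GJ} J. Glimm and A. Jaffe, \emph{Quantum Physics: A Functional Integral Point of View}, 2nd ed., Springer, 1987.

\bibitem[Gra82]{Gra} R. Graham, \emph{Correlation inequalities for the truncated two-point function of an Ising ferromagnet}, J. Statist. Phys. 29 (1982).

\bibitem[Gri06]{Gri} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem[JK95]{JK} W. Janke and S. Kappler, \emph{2D Potts model correlation lengths: numerical evidence for $\xi_o=\xi_d$ at $\beta_t$}, Europhys. Lett. 31 (1995).

\bibitem[Kad66]{Kad} L. P. Kadanoff, \emph{Spin-spin correlations in the two-dimensional Ising model}, Nuovo Cimento B 44 (1966).

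\bibitem[LL10]{LL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem[OV18]{OV18} S. Ott and Y. Velenik, \emph{Potts models with a defect line}, Comm. Math. Phys. 362 (2018).

\bibitem[OV19]{OV19} S. Ott and Y. Velenik, \emph{Asymptotics of even--even correlations in the Ising model}, Probab. Theory Related Fields 175 (2019).

\bibitem[Spe74]{Spe} T. Spencer, \emph{The absence of even bound states for $\lambda(\varphi^4)_2$}, Comm. Math. Phys. 39 (1974).

\bibitem[Wu66]{Wu} T. T. Wu, \emph{Theory of Toeplitz determinants and the spin correlations of the two-dimensional Ising model. I}, Phys. Rev. 149 (1966).

\end{thebibliography}
\end{document}
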